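\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\EK}{EK}
\DeclareMathOperator{\disc}{disc}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
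\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\ol}{\overline}

\title[Critical values of prehomogeneous zeta functions]{Deligne's Periods and the Critical Values of Prehomogeneous Zeta Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of Deligne's conjecture for Sato--Shintani zeta functions twisted by algebraic Hecke characters, over totally imaginary fields and for arbitrary CM-types. Each critical value is a multiple of an explicit period by an element of the coefficient field. This covers the zeta functions of cubic, quartic and quintic rings, and there is a version for Dirichlet series of special cycles. Hecke $L$-functions, treated by Blasius and Kufner, are the case of tori. The main step is an algebraic lift of the Eisenstein--Kronecker classes of Kings--Sprang to cohomology with compact support.
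\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Deligne's conjecture \cite{De} predicts the critical values of a motivic $L$-function up to a factor in the coefficient field. For algebraic Hecke characters it was proved by Blasius \cite{Bl} over CM-fields and by Kufner \cite{Ku} in general. A Hecke $L$-function is the zeta function of the simplest prehomogeneous vector space, the line with its action of $\Gm$. In this paper we show that the conjecture has an exact counterpart for other prehomogeneous vector spaces. Their zeta functions \cite{SS} have in general no Euler product and are not attached to motives.

Let $L$ be a totally imaginary field, $L_f$ its ring of finite adeles and $V$ an $L$-vector space of dimension $n$. Let $G\subset\GL(V)$ be a connected reductive group containing the scalars. Assume that $G$ has an open orbit $V^\circ=\{P\neq0\}$, where $P(gx)=\det(g)P(x)$, and suppose first that the stabilizers $G_x$ of points $x\in V^\circ$ are finite. Let $T$ be a number field and $\chi:G(L_f)\to T^\times$ a locally constant character. We call $\chi$ \emph{critical} if its restriction to $G(L)$ is the character of a function
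\[
w=R^-/(P_\Phi R^+).
\]
Here $\Phi$ is a CM-type, $P_\Phi=\prod_{\sigma\in\Phi}\sigma P$, and $R^+$ and $R^-$ are relatively invariant polynomials in the coordinates belonging to $\Phi$ and $\ol\Phi$, respectively. For a Schwartz function $\varphi:V\otimes_L L_f\to T$ put
\[
Z(\varphi,\chi,s)=\sum_{x\in G(L)\backslash V^\circ(L)}\frac{w(x)}{|G_x(L)|}\int_{G(L_f)}\varphi(gx)\chi(g)|P(gx)|^s\,dg\ \in T\otimes\CC .
\]
For $G=\Gm$ one recovers critical Hecke characters and their $L$-functions.

The restriction $\omega$ of $\chi$ to the scalars is a critical Hecke character, so it has a Deligne period $c^+(\omega)$. We define
\[
\Omega(\omega)=c^+(\omega)\cdot\bp\cdot\Delta^{n-1}\in(T\otimes\CC)^\times/T^\times .
\]
The factor $\bp$ is the product, over the CM-type, of the periods of $(2\pi i)^{-n}dx/P$ on $V^\circ(\CC)$. The factor $\Delta$ is a square root of an element of $T$, namely of the discriminant of $L^+$ if $L$ is a CM-field.

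\begin{theorem*}[Theorem \ref{main}]
Let $\chi$ be critical. Assume that $(G,V)$ is of parabolic type, or that $\varphi$ satisfies the two local conditions of Definition \ref{admissible}. Then $Z(\varphi,\chi,s)$ is meromorphic on $\CC$ and holomorphic at $s=0$, and
\[
Z(\varphi,\chi,0)\in T\cdot\Omega(\omega).
\]
\end{theorem*}

The point $s=0$ need not lie in the range of convergence. If the stabilizers have positive dimension, each $x\in V^\circ(L)$ defines a cycle on a locally symmetric space $Y$ of $G$. The second part of Theorem \ref{main} shows that the critical values of the Dirichlet series of these cycles lie in $H^\ast(Y,T)\cdot\Omega(\omega)$.

The spaces which parametrize cubic, quartic and quintic rings \cite{Sh,WY,BSW} are of parabolic type. For them $\Omega(\omega)$ is $\Delta$ times the Deligne period of $L(\omega,-\ell)$, with $\ell=1,4,16$ (Corollary \ref{split}). The simplest instance resembles Hurwitz's formula for $\sum\lambda^{-4k}$. For even $k\geq4$ one has
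\begin{equation}\tag{$\ast$}\label{hurwitz}
\sum_{R}\frac{1}{|\Aut R|\,\disc(R)^k}\ \in\ \QQ\cdot\frac{\varpi^{4k}}{\pi},\qquad \varpi=2\int_0^1\frac{dt}{\sqrt{1-t^4}},
\end{equation}
where $R$ runs through the cubic $\ZZ[i]$-algebras of non-zero discriminant.

For $G=\Res_{L'/L}\Gm$ the theorem compares $L(\chi,0)$ with the period of $\chi|_{L_f^\times}$. This comparison was announced by Harder--Schappacher \cite{HS}. It follows from \cite{Ku}, and Jin--Liu--Sun \cite{JLS} have given another proof of Deligne's conjecture in this case. Kings--Sprang \cite{KS} had earlier proved algebraicity by means of equivariant coherent classes on CM abelian varieties, and Bergeron--Charollois--Garc\'ia \cite{BCG} treated extensions of imaginary quadratic fields. Over $\QQ$, rationality at non-positive integers is known for some prehomogeneous zeta functions, for example through the explicit formulas surveyed in \cite{IS}.

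Our theorem goes beyond the class of motivic $L$-functions, but it settles no further motivic case. In particular, we prove nothing about non-critical Hecke $L$-values, or about the central values of non-monomial Artin twists of Hecke characters.

\subsection*{Outline of the argument}

\subsubsection*{Short summary}
Let $N=n[L:\QQ]/2$. An arithmetic group $\Gamma\subset G(L)$ acts on a CM abelian variety $A$ of dimension $N$ with $H_1(A,\QQ)=V$. Following Kings--Sprang, we obtain from $A$ a class in $H^{N-1}(\Gamma,\CC)$ whose behaviour under $\Aut(\CC)$ is known. We represent it by a theta series of Mathai--Quillen type, as in \cite{BCG}, and identify it with the zeta value. The Galois action involves only two scalars, which do not depend on $(G,V)$. We can therefore eliminate them by comparison with $G=\Gm$, where Kufner's theorem applies. Kufner's observation that conjugation of these classes introduces a sign accounts for the factor $\Delta$.

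\subsubsection*{Compact support}
For finite stabilizers $N-1=\dim Y$. In the examples above $Y$ is not compact, so $H^{N-1}(\Gamma,\CC)=0$ and the class must be lifted to $H^{N-1}_c(Y,\CC)$. Far out in a cusp, the short lattice vectors span a subspace $W$ such that $P$ vanishes on $W$ and the dual invariant vanishes on $W^\perp$. Our coefficient sheaf is then acyclic along the abelian subvariety defined by $W$. This trivializes the class at infinity in a purely algebraic way.

\subsection*{Outline of the paper}
Section \ref{sec1} defines the cycles, zeta functions and periods, and Section \ref{sec2} describes the cusps. In Section \ref{sec3} we construct the algebraic classes and compute their conjugates. Section \ref{sec4} relates them to zeta values. Section \ref{sec5} removes the conditions on the test function, and Section \ref{sec6} contains the proof of the main theorem.

\subsection*{Notations}
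We write $J_F$ for the set of complex embeddings of a number field $F$. Let $[L:\QQ]=2d$ and $\Nm=N_{L/\QQ}$, and fix an ordering of the infinite places of $L$. A CM-type $\Phi=\{\sigma_1,\dots,\sigma_d\}$ is always induced from a CM-subfield and ordered accordingly. For $\tau\in\Aut(\CC)$ let $\varepsilon_\Phi(\tau)$ be the sign of the bijection $\tau:\Phi\to\tau\Phi$ of ordered sets. We put
\[
V_f=V\otimes_LL_f,\qquad V_\infty=V\otimes_\QQ\RR,\qquad V_\sigma=V\otimes_{L,\sigma}\CC,\qquad V_\Phi=\bigoplus_{\sigma\in\Phi}V_\sigma,\qquad N=nd .
\]
Thus $V\otimes_\QQ\CC=V_\Phi\oplus V_{\ol\Phi}$, and the projection identifies $V_\infty$ with $V_\Phi$. Elements of $T\otimes\CC$ have components indexed by $\iota\in J_T$. For a function $\varphi$ on $V_f$ we write $\varphi_g(x)=\varphi(gx)$. The symbol $|\cdot|$ on $L_f^\times$ is the idele norm, and Haar measures give rational volume to compact open subgroups. Algebraic Hecke characters are locally constant characters of $L_f^\times$ which are algebraic on $L^\times$, as in \cite{Ku}.

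\section{Prehomogeneous vector spaces}\label{sec1}

In this section we introduce the objects which appear in the main theorem.

\subsection{Unimodular spaces}

\begin{definition}
A \emph{unimodular space} over $L$ consists of a connected reductive group $G\subset\GL(V)$ containing the scalars and a polynomial $P\in L[V]$ with $P(gx)=\det(g)P(x)$, such that $V^\circ=\{P\ne0\}$ is a single orbit over $\ol L$. We speak of the \emph{finite case} if the stabilizers of points of $V^\circ$ are finite, and of the \emph{infinite case} otherwise.
\end{definition}

If $G$ has an open orbit with finite stabilizers, the determinant of the map $\operatorname{Lie}G\to V$, $\alpha\mapsto\alpha x$, is such a polynomial $P$. Examples of the infinite case are square matrices under left and right multiplication, alternating matrices of even size and symmetric matrices of odd size.

We say that $(G,V)$ is of \emph{parabolic type} if $V=\fm_1$ for a $\ZZ$-graded semisimple Lie algebra $\fm$ over $L$, and $G$ is the image of the connected group with Lie algebra $\fm_0$. The line arises from type $A_1$. The spaces for cubic, quartic and quintic rings arise from $G_2$, $F_4$ and $E_8$, cf.\ \cite{WY}.

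Put $G_\infty=G(L\otimes\RR)$. By \cite{Mo1} there is a hermitian form $h_0=|\cdot|^2$ on $V_\infty$, an orthogonal sum over the infinite places, such that $G_\infty$ is stable under adjoints. Let $K\subset G_\infty$ be the unitary subgroup and $\fp\subset\operatorname{Lie}G_\infty$ the space of self-adjoint elements.

The map $z\mapsto h_0(\cdot,z)$ carries orbits in $V$ to orbits in the dual $V^\ast$. Hence $V^\ast$ is unimodular too, with a polynomial $P^\ast$. A relative invariant is determined up to a scalar by its character. Since $G$ is reductive, each relatively invariant polynomial $R$ on $V$ has a unique \emph{dual} $Q$. This is the relatively invariant polynomial on $V^\ast$ with the inverse character and with $Q(\partial)R=1$.

\subsection{Special cycles}\label{cycles}

Let $X^+$ be the space of forms $h=|g\,\cdot|^2$ with $g\in G_\infty$, and put $\det h=\Nm\det g$. Let $G^1\subset G_\infty$ be the kernel of $\Nm\circ\det$. Then $X^+=\RR_{>0}\times X$, where $X=\{\det h=1\}$ is the symmetric space of $G^1$.

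The set $\{\Nm P=1\}\subset V_\infty$ is a closed $G^1$-orbit. By the Kempf--Ness theorem \cite{RS}, its vectors of minimal length form one $K$-orbit $M=\prod_{v\mid\infty}M_v$, and their stabilizers are stable under adjoints. Therefore, for $x\in V^\circ_\infty$, the function $h\mapsto|x|_h$ on $X$ attains its minimum on a single orbit $X_x$ of the stabilizer of $x$. This orbit is totally geodesic of codimension $N-1$.

There are constants $C,\epsilon>0$ such that
\begin{equation}\label{growth}
e^{\epsilon r}\ll|x|_h\cdot\Nm P(x)^{-1/2N}\ll e^{Cr},\qquad r=\dist(h,X_x).
\end{equation}
Indeed, by equivariance we may assume that $x\in M$ and that $h$ lies on a geodesic normal to $X_x$ at $h_0$. The upper bound is then clear. The lower bound holds because $\log|x|_h$ is convex along geodesics and is larger than its minimum on the compact normal unit sphere.

For $x\in M_v$ the space $\fp_vx$ is a real form of $V\otimes_LL_v$, and $T_xM_v=i\fp_vx$. Since $dx/P$ is invariant, the spaces $\fp_vx$ have a $K$-invariant orientation $o_v$, which we fix. For $x\in M$ let $\fn_x$ be the orthogonal complement in $\fp$ of the annihilator of $x$. The space $\fn_x\cong\fp x$ is oriented by $\prod o_v$. This orients the slice
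\[
F_x=\{|e^\alpha\cdot|^2:\alpha\in\fn_x\}\subset X^+ ,
\]
which is the product of $\RR_{>0}$ with a normal slice to $X_x$ in $X$. By translation we obtain oriented slices $F_x$ and an equivariant co-orientation of $X_x$ for all $x\in V_\infty^\circ$. None of this depends on a CM-type.

Let $\Gamma\subset G(L)$ be a torsion-free arithmetic subgroup and $Y=\Gamma\backslash X$. Put
\[
\rH=H^{N-1}_c(Y,\QQ)=\QQ\ \text{ in the finite case},\qquad \rH=H^{N-1}(Y,\QQ)\ \text{ in the infinite case}.
\]
For $x\in V^\circ(L)$ the family $(X_{x'})_{x'\in\Gamma x}$ is locally finite by \eqref{growth}, so it defines a class $[x]\in\rH$. In the finite case $X_x$ is a point and $[x]=1$. For $a\in L^\times$ we have $[ax]=[x]$, since $(L\otimes\RR)^\times$ is connected and commutes with $\Gamma$.

\subsection{Zeta functions}

\begin{definition}
A \emph{critical weight} over $T$ is a rational function $w$ on the $T$-vector space $V\otimes_\QQ T$ such that, for every $\iota\in J_T$,
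\[
w_\iota=R_\iota^-/(P_{\Phi_\iota}R_\iota^+).
\]
Here $\Phi_\iota$ is a CM-type, and $R^+_\iota$, $R^-_\iota$ are non-zero relatively invariant polynomials on $V_{\Phi_\iota}$, $V_{\ol\Phi_\iota}$. A locally constant character $\chi:G(L_f)\to T^\times$ is \emph{critical} if there is a critical weight with $w(\gamma x)=\chi(\gamma)w(x)$ for all $\gamma\in G(L)$.
\end{definition}

Let $\mu_\iota(\sigma)$ be the degree of $w_\iota$ in the variable $V_\sigma$. Then $\Phi_\iota$ is the set where $\mu_\iota$ is negative, so $\Phi_{\tau\iota}=\tau\Phi_\iota$. We choose $R^+$ and $R^-$ to be defined over $T$.

Let $\varphi:V_f\to T$ be a Schwartz function, and suppose that $\Gamma$ fixes $\varphi$ and $w$. We put
\[
\zeta_\Gamma(\varphi,w,s)=\sum_{x\in\Gamma\backslash V^\circ(L)}\varphi(x)\,w(x)\Nm P(x)^{-s}\,[x]\ \in\rH\otimes T\otimes\CC .
\]
Absolute convergence for $\Re s\gg0$ is part of Theorem \ref{values}.

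Let $\omega:L_f^\times\to T^\times$ be an algebraic Hecke character with $w(ax)=\omega(a)w(x)$ for $a\in L^\times$. Then $\omega_\iota$ has infinity-type $\mu_\iota$, so it is critical with respect to $\Phi_\iota$. The function
\[
a\longmapsto\omega(a)|a|^{ns}\zeta_\Gamma(\varphi_a,w,s)
\]
factors through a finite quotient of $L_f^\times/L^\times$. We denote its average by $Z_\Gamma(\varphi,w,\omega,s)$.

In the finite case, let $\chi$ be critical with restriction $\omega$ to the scalars, and let $Z(\varphi,\chi,s)$ be as in the introduction. Choose a compact open subgroup $U\subset\ker\chi$ fixing $\varphi$, and write $G(L_f)=\coprod_jUg_jG(L)$. Put $\Gamma_j=G(L)\cap g_j^{-1}Ug_j$ and take $\Gamma\subset\bigcap_j\Gamma_j$. Splitting the integral along the double cosets and averaging over the scalars gives
\begin{equation}\label{adelic}
Z(\varphi,\chi,s)=\sum_j\frac{\operatorname{vol}(U)}{[\Gamma_j:\Gamma]}\,\chi(g_j)|\det g_j|^s\,Z_\Gamma(\varphi_{g_j},w,\omega,s).
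\end{equation}

\begin{definition}\label{admissible}
A Schwartz function $\varphi$ on $V_f$ is \emph{admissible} if there are finite places $v\neq v'$ such that:
\begin{enumerate}
\item $P(x_v)\neq0$ on the support of $\varphi$;
\item on the support of the Fourier transform $\hat\varphi$, one has $P^\ast(\xi_{v'})\ne0$ in the finite case, and $\xi_{v'}\neq0$ in the infinite case.
\end{enumerate}
\end{definition}

Both conditions are preserved by $G(L_f)$. They are also preserved when $\tau\in\Aut(\CC)$ is applied to the values of $\varphi$, because this multiplies the support of $\hat\varphi$ by an element of $\hat\ZZ^\times$.

\subsection{Periods}

Fix a volume form $dx$ on $V$ over $L$. For $\sigma\in J_L$ inducing the place $v$, regard $M_v$ as a cycle in $V_\sigma$. Orient it by $i\cdot o_v$, using the complex structure of $V_\sigma$. Define
\[
p_\sigma=(2\pi i)^{-n}\int_{M_v}\sigma(dx/P),\qquad \bp_\iota=\prod_{\sigma\in\Phi_\iota}p_\sigma .
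\]
The integrand is $K$-invariant and non-zero, so $p_\sigma\ne0$. We have $p_{\ol\sigma}=\ol{p_\sigma}$, and $p_\sigma=1$ for $G=\Gm$ with the obvious choices.

Choose $b_1,\dots,b_d\in T\otimes L$ such that
\[
\Delta_\iota=\det\big((\iota\otimes\sigma)(b_j)\big)_{\sigma\in\Phi_\iota,\,j}
\]
is non-zero for all $\iota$. Then
\begin{equation}\label{Delta}
\tau(\Delta_\iota)=\varepsilon_{\Phi_\iota}(\tau)\Delta_{\tau\iota}.
\end{equation}
In particular $\Delta^2\in T^\times$. We put $\Omega(\omega)=c^+(\omega)\,\bp\,\Delta^{n-1}$.

We use the following result in its published form.

\begin{theorem}[Blasius, Kufner \cite{Ku}]\label{kufner}
If $\omega$ is a critical algebraic Hecke character of $L$ with values in $T$, then $L(\omega,0)\in T\cdot c^+(\omega)$.
\end{theorem}

Since $L(\omega,0)$ may vanish, it is convenient to work with a quotient of two other values.

\begin{lemma}\label{quotient}
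The values $L(\omega^2,0)$ and $L(\omega^3,0)$ are invertible in $T\otimes\CC$, and
\[
L(\omega^3,0)/L(\omega^2,0)\in T^\times\cdot c^+(\omega)\Delta .
\]
\end{lemma}

\begin{proof}
Both characters are critical with respect to the same types $\Phi_\iota$, and neither has weight $-1$. Their values at $0$ are therefore non-central critical values. Such values are non-zero, by the non-vanishing of Hecke $L$-functions on and to the right of the edge of the critical strip and by the functional equation.

Choose a $T\otimes L$-basis $e$ of the de Rham realization of the motive of $\omega$. Choose $T$-bases $\gamma_\sigma$ of its Betti realizations with $F_\infty\gamma_\sigma=\gamma_{\ol\sigma}$. In the $(\iota,\sigma)$-component write $\gamma_\sigma=\pi_{\iota,\sigma}e$. This component lies in $F^0$ exactly when $\sigma\notin\Phi_\iota$. Computing $c^+$ in the bases $\gamma_\sigma+\gamma_{\ol\sigma}$ and $b_je$ gives
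\begin{equation}\label{cplus}
c^+(\omega)_\iota=\Delta_\iota^{-1}\prod_{\sigma\in\Phi_\iota}\pi_{\iota,\sigma}.
\end{equation}
The $\pi_{\iota,\sigma}$ are multiplicative in tensor products, so $c^+(\omega^k)\Delta=(c^+(\omega)\Delta)^k$. Now apply Theorem \ref{kufner}.
\end{proof}

\section{Reduction theory}\label{sec2}

In this section we are in the finite case. We cover the cusps of $Y$ by open sets indexed by subspaces of $V$. For $h\in X$ put $\hgt(h)=\exp\dist(\Gamma h,h_0)$.

\begin{lemma}\label{long}
Let $\Lambda\subset V$ be a lattice. There is $\epsilon>0$ such that $|x|_h\gg\hgt(h)^\epsilon$ for all $h\in X$ and $x\in\Lambda\cap V^\circ$. The same holds for $V^\ast$ with the dual norms.
\end{lemma}

\begin{proof}
Let $S$ be a maximal $\QQ$-split torus in the kernel of $\Nm\circ\det$ on $\Res_{L/\QQ}G$. By reduction theory \cite{Bo}, every element of $G^1$ has the form $c\,a\,\beta\gamma$, with $c$ in a fixed compact set, $a\in S(\RR)^0$, $\beta$ in a fixed finite subset of $G(L)$, and $\gamma\in\Gamma$. For the corresponding form $h$ we have $\hgt(h)\ll\|a\|^C$ and $|x|_h\asymp|ax'|$. Here $x'=\beta\gamma x$ lies in $V^\circ$ and in a fixed lattice.

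The $G^1$-orbit of $x'$ is closed with finite stabilizer, so $a\mapsto ax'$ is proper. Hence the weights of $S$ occurring in $x'$ contain $0$ in the interior of their convex hull. There are only finitely many sets of weights. The non-zero weight components of $x'$ are bounded below, since they lie in a fixed lattice. Thus $|ax'|\gg\|a\|^{\epsilon'}$. The same argument applies to $V^\ast$.
\end{proof}

Let $\cW$ be the partially ordered set of $L$-subspaces $W\subset V$ with
\[
P|_W=0\qquad\text{and}\qquad P^\ast|_{W^\perp}=0 .
\]
Fix a $\Gamma$-stable $\mathcal O_L$-lattice $\Lambda_0\subset V$. For $c\in(1,2)$ let $W_c(h)$ be the $L$-span of the vectors $x\in\Lambda_0$ with $|x|_h<c$.

\begin{lemma}\label{short}
The space $W_c(h)$ is spanned over $\QQ$ by vectors of $\Lambda_0$ of bounded $h$-length. It belongs to $\cW$ if $\hgt(h)$ is large enough.
\end{lemma}

\begin{proof}
Put $W=W_c(h)$. For the first claim, multiply the short vectors by a $\ZZ$-basis of $\mathcal O_L$. If $P|_W\neq0$, then $P$ is non-zero on some combination of these bounded vectors with coefficients in $\{0,\dots,n\}$. By Lemma \ref{long} this bounds $\hgt(h)$.

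The torus $W_\infty/(\Lambda_0\cap W)$ has bounded diameter. So it is covered by a bounded number $k_0$ of sets of diameter less than $1/2$. Let $x\in\Lambda_0\setminus W$ have distance $\rho$ from $W_\infty$. By the pigeonhole principle, some $kx$ with $1\le k\le k_0$ is congruent modulo $\Lambda_0\cap W$ to a vector of length less than $1/2+k_0\rho$. That vector is not in $W$, so its length is at least $1$. Hence $\rho\geq1/(2k_0)$.

The lattice $\Lambda_0/(\Lambda_0\cap W)$ therefore has minimum bounded below. By Mahler's transference theorem, its dual lattice in $W^\perp$ contains a spanning set of vectors of bounded length. As before, $P^\ast|_{W^\perp}=0$ if $\hgt(h)$ is large.
\end{proof}

Let $X_\infty=\{\hgt>H_0\}$ with $H_0$ large. Its complement is compact modulo $\Gamma$. For $W\in\cW$ let $X_W$ be the set of $h\in X_\infty$ such that $W_c(h)=W$ for all $c$ in some non-empty open interval.

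The $X_W$ form a locally finite, $\Gamma$-equivariant open cover of $X_\infty$. Its members can only meet if their indices form a chain. For each $h$, the function $c\mapsto W_c(h)$ is constant on an interval of length $1/(n+1)$. So the cover has a positive Lebesgue number, and it has an equivariant partition of unity with bounded derivatives.

The resulting map $X_\infty\to|\cW|$ to the nerve gives a homomorphism
\begin{equation}\label{nerve}
H^{N-1}_\Gamma(\mathrm{pt},|\cW|;\QQ)\longrightarrow H^{N-1}_\Gamma(X,X_\infty;\QQ)\longrightarrow H_c^{N-1}(Y,\QQ)=\rH .
\end{equation}
The left-hand side is the relative equivariant cohomology of the map $|\cW|\to\mathrm{pt}$. The homomorphism \eqref{nerve} does not involve a CM-type.

\section{Eisenstein--Kronecker classes}\label{sec3}

We construct a variant of the classes of \cite{KS}. In place of the completed Poincar\'e bundle we use a sheaf twisted by a non-trivial torsion line bundle. It has no cohomology, and this is what makes the lift to compact support canonical.

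\subsection{Construction}

Call a non-zero Schwartz function $f:V_f\to\CC$ \emph{elementary} if its restriction to $V$ is supported on one coset $y+\Lambda$ of a lattice and satisfies $f(x+\lambda)=\psi(\lambda)f(x)$ for a character $\psi$ of $\Lambda$.

Every admissible function is a finite sum of admissible elementary functions. To see this, write its Fourier transform at $v'$, and its components away from $v'$, as combinations of characteristic functions of small cosets.

Let $f$ be admissible, elementary and $\Gamma$-invariant. Then $y\notin\Lambda$ and $\psi\neq1$. For a CM-type $\Phi$ put
\[
A=V_\Phi/\Lambda,\qquad B=(V\otimes\CC)/\ker\psi .
\]
Then $A$ is an abelian variety, and $B$ is the universal vector extension of $V_\Phi/\ker\psi$. We write $(z,u)\in V_\Phi\oplus V_{\ol\Phi}$ for the coordinates on $B$, and $\pi:B\to A$ for the projection.

Fix $m\geq0$. Let $\cF\subset\pi_\ast\mathcal O_B$ be the sheaf of functions $F$ of degree at most $m$ along the fibres with
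\[
F(\cdot+\lambda)=\psi(\lambda)^{-1}F\qquad(\lambda\in\Lambda).
\]
It is a $\Gamma$-equivariant algebraic vector bundle. Its filtration by degree shows that it is a successive extension of copies of a non-trivial torsion line bundle. Hence $R\Gamma(A,\cF)=0$.

The local cohomology of $\cF$ at $0$ is concentrated in degree $N$. The formal logarithm of $B$ identifies it with
\[
D_\Phi=\CC[V_{\ol\Phi}]_{\le m}\otimes\Sym V_\Phi\otimes\det V_\Phi .
\]
Here $R\otimes Q\otimes e$ corresponds to $\pm R(u)\,Q(-\partial_z)(z_1\cdots z_N)^{-1}$, in coordinates with $dz(e)=1$. The sign depends only on $N$ and is fixed in the proof of Proposition \ref{represent}. The localization sequence gives
\begin{equation}\label{residue}
H^{N-1}_\Gamma(A\setminus\{0\},\cF)\cong D_\Phi^\Gamma .
\end{equation}
For $\delta\in D_\Phi^\Gamma$ let $\EK(\delta)$ be the class with residue $\delta$.

The element $y\in V$ defines a torsion point of $B$. The functional $\ev_f(F)=f(y)F(y)$ depends only on the coset $y+\Lambda$, so it is $\Gamma$-invariant.

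\begin{definition}
In the infinite case we put
\[
E_\Phi(f,\delta)=\ev_f\EK(\delta)\in H^{N-1}(\Gamma,\CC)=\rH\otimes\CC .
\]
\end{definition}

\subsection{The lift to compact support}

Now consider the finite case. For $W\in\cW$ let $A_W\subset A$ be the abelian subvariety with Lie algebra $W_\Phi$.

\begin{lemma}\label{acyclic}
The translate $y+A_W$ does not contain $0$, and $R\Gamma(y+A_W,\cF)=0$.
\end{lemma}

\begin{proof}
By admissibility $y+\Lambda\subset V^\circ$, so this coset does not meet $W$. This proves the first claim.

Suppose that $\psi$ is trivial on $\Lambda\cap W$. Then $\psi=\exp(2\pi i\Tr\xi)$ for some $\xi\in W^\perp$. One of $\pm\xi$ lies in the support of $\hat f$, which contradicts $P^\ast|_{W^\perp}=0$. So the torsion line bundle remains non-trivial on $y+A_W$.
\end{proof}

Consider the semi-simplicial scheme $\mathcal A_\bullet$ with
\[
\mathcal A_j=\coprod_{W_0\subsetneq\dots\subsetneq W_j}(y+A_{W_0}),\qquad W_i\in\cW .
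\]
It maps equivariantly to $A\setminus\{0\}$, and the point $y$ defines a map from the nerve of $\cW$ to $\mathcal A_\bullet$. By Lemma \ref{acyclic} we obtain
\[
H^{N-1}_\Gamma(A\setminus\{0\},\cF)\xleftarrow{\ \sim\ }H^{N-1}_\Gamma(A\setminus\{0\},\mathcal A_\bullet;\cF)\xrightarrow{\ \ev_f\ }H^{N-1}_\Gamma(\mathrm{pt},|\cW|;\CC).
\]

\begin{definition}
In the finite case we let $E_\Phi(f,\delta)\in\rH\otimes\CC=\CC$ be the image of $\EK(\delta)$ under these maps followed by \eqref{nerve}.
\end{definition}

\subsection{Conjugation}

For $\tau\in\Aut(\CC)$, the map $1\otimes\tau$ on $V\otimes\CC$ induces a semilinear map $D_\Phi\to D_{\tau\Phi}$, which we write as $\delta\mapsto\delta^\tau$.

\begin{proposition}\label{conjugation}
For every CM-type $\Phi$ and every $\tau\in\Aut(\CC)$ there are $a\in L_f^\times$ and $b\in(L\otimes\CC)^\times$, depending only on $\Phi$ and $\tau$, such that
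\[
\tau\big(E_\Phi(f,\delta)\big)=E_{\tau\Phi}\big((\tau\circ f)_{a^{-1}},\,b\cdot\delta^\tau\big)
\]
for all unimodular spaces and all $\Gamma$, $f$ and $\delta$.
\end{proposition}

\begin{proof}
Let $A_0=\CC^\Phi/\mathcal O_L$. Its conjugate $A_0^\tau$ has type $\tau\Phi$. Choose an $L$-basis of $H_1(A_0^\tau,\QQ)$. On rational adelic Tate modules, $\tau$ is then an $L_f$-linear automorphism of $L_f$, that is, multiplication by some $a$. On the Lie algebras of the universal vector extensions, $\tau$ is an $L$-linear and $\tau$-semilinear bijection of $L\otimes\CC$. So it equals $b\cdot(1\otimes\tau)$ for some $b$.

In the isogeny category $A=A_0\otimes_LV$, and $A_W=A_0\otimes_LW$. Hence the conjugates of $A$, $B$ and $A_W$ are the varieties attached to the type $\tau\Phi$, the lattices $a\Lambda$ and $a\ker\psi$, and the same subspace $W$. These identifications commute with $\Gamma$. Under them $\tau$ acts by $a$ on torsion points and by $b\cdot(1\otimes\tau)$ on Lie algebras.

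Consequently $\tau$ carries $\cF$, $\mathcal A_\bullet$ and $\ev_f$ to the objects attached to $(\tau\circ f)_{a^{-1}}$. It carries $\delta$ to $b\cdot\delta^\tau$, because the formal logarithm commutes with $\tau$. All remaining steps of the construction are functorial for isomorphisms of schemes, and \eqref{nerve} is defined over $\QQ$.
\end{proof}

\section{Theta forms and special values}\label{sec4}

We now compute $E_\Phi(f,\delta)$ with differential forms. The CM-type $\Phi$ is fixed throughout this section.

\subsection{Theta forms}

For $z\in V_\Phi$ and $h\in X^+$ let $\xi=h(\cdot,z)\in V_\Phi^\ast$. It is antiholomorphic in $z$, and $\langle\xi,z\rangle=|z|_h^2$. For $\delta=R\otimes Q\otimes e$ put
\[
\phi_\delta=R(u)\,Q(\xi)\,e^{-\langle\xi,z\rangle}\,d\xi,\qquad d\xi=d\xi_1\wedge\dots\wedge d\xi_N ,
\]
where $d\xi$ is the volume form $e$ on $V_\Phi^\ast$. Extend this definition linearly in $\delta$. The form $\phi_\delta$ is closed for $D=\bar\partial+d_{X^+}$, since $D\langle\xi,z\rangle=\langle d\xi,z\rangle$. It is $\Gamma$-invariant if $\delta$ is. Define
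\[
\Theta=\sum_{\lambda\in\Lambda}\psi(\lambda)\,\phi_\delta\big((z,u)+\lambda,h\big),\qquad \eta=\int_{t\in\RR_{>0}}\Theta(z,u,th).
\]
The integral is integration along the fibres of $X^+\to X$.

As $t\to\infty$, the form $\Theta$ decays rapidly away from $z\in\Lambda$. As $t\to0$, it decays rapidly everywhere, by Poisson summation and $\psi\neq1$. So $\eta$ is a $D$-closed, $\Gamma$-invariant, $\cF$-valued form of degree $N-1$ on $(A\setminus\{0\})\times X$. Since $\Gamma$ acts freely on the contractible space $X$, invariant forms compute analytic equivariant cohomology.

\begin{proposition}\label{represent}
The form $\eta$ represents $\EK(\delta)$.
\end{proposition}

\begin{proof}
Analytic classes are also determined by their residues, for the same reasons as in \eqref{residue}. The residue can be computed at a fixed $h$. Near $z=0$, the form $\eta$ differs by a smooth closed form from
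\[
\int_t\phi_\delta=R(u)\,Q(-\partial_z)\,\frac{(N-1)!}{\langle\xi,z\rangle^N}\sum_j(-1)^{j-1}\xi_j\,d\xi_1\wedge\dots\widehat{d\xi_j}\dots\wedge d\xi_N .
\]
The expression following $Q(-\partial_z)$ is the Bochner--Martinelli kernel. It represents $\pm(z_1\cdots z_N)^{-1}$, with a sign depending only on $N$. We use this sign in the identification with $D_\Phi$.
\end{proof}

In the infinite case it follows that $E_\Phi(f,\delta)$ is the class of the form $\ev_f\eta$ on $Y$. The finite case needs an estimate at the cusps.

\begin{proposition}\label{integral}
In the finite case $\ev_f\eta$ is rapidly decreasing, and
\[
E_\Phi(f,\delta)=\int_Y\ev_f\eta .
\]
\end{proposition}

\begin{proof}
For a chain $W_\bullet=(W_0\subsetneq\dots\subsetneq W_j)$ in $\cW$ put $X_{W_\bullet}=\bigcap_iX_{W_i}$. Let $\mathcal K$ be the \v Cech double complex of $\Gamma$-invariant families of $\cF$-valued forms on the spaces
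\[
(y+A_{W_0})\times X_{W_\bullet}.
\]
It has finitely many columns. Call a family \emph{rapidly decreasing} if all its derivatives are $O(\hgt(h)^{-k})$ for every $k$ on the region $\dist(h,h_0)\le\log\hgt(h)+1$. This region meets every $\Gamma$-orbit. On it, the norms defined by $h$ and by $h_0$ agree up to a fixed power of $\hgt(h)$. Let $\mathcal K_{\mathrm{rd}}\subset\mathcal K$ be the subcomplex of rapidly decreasing families.

\emph{Step 1: the restriction of $\eta$ lies in $\mathcal K_{\mathrm{rd}}$.} Let $h\in X_W$ and $z\in y+W_\infty$. By Lemma \ref{short}, each $z+\lambda$ lies within bounded $h$-distance of a point of $y+\Lambda\subset V^\circ$. So Lemma \ref{long} gives $|z+\lambda|_h\gg\hgt(h)^\epsilon$ when $\hgt(h)$ is large. This bounds $\Theta(z,u,th)$ for $t\geq1$.

For $t\le1$ we use Poisson summation. The frequencies lie in a lattice of $V^\ast$ and satisfy $P^\ast\neq0$. By Lemma \ref{long} their length is also $\gg\hgt(h)^\epsilon$. In both ranges, and for all derivatives, we get
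\begin{equation}\label{decay}
\Theta(z,u,th)=O\big(\hgt(h)^{-k}\min(t,t^{-1})^k\big)\quad\text{for every }k .
\end{equation}

\emph{Step 2: the columns of $\mathcal K$ and $\mathcal K_{\mathrm{rd}}$ are acyclic.} Let $\ol z\in V_{\ol\Phi}$ be the conjugate of $z$. The coordinate $u-\ol z$ is $\Lambda$-invariant. It splits $\cF$, as a smooth equivariant bundle, into a flat line bundle tensored with $\CC[V_{\ol\Phi}]_{\le m}$. Accordingly $\bar\partial=\bar\partial_0+\bar\partial_1$, where $\bar\partial_1$ lowers the polynomial degree.

Let $\kappa$ be the Hodge homotopy for $\bar\partial_0$ on the flat torus $y+A_{W_0}$ with the metric $h$. On a Fourier mode of frequency $\nu$ it is contraction with a vector of length $\asymp|\nu|_h^{-1}$. By the proof of Lemma \ref{acyclic}, all frequencies are non-zero. They take values with a fixed denominator on $\Lambda\cap W_0$. By Lemma \ref{short} they therefore satisfy $|\nu|_h\gg1$. So $\kappa$ and its derivatives in $h$ are bounded on Sobolev spaces. The Sobolev constants grow polynomially in $\hgt(h)$, and hence $\kappa$ preserves rapid decay.

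The operator $\kappa$ is $\Gamma$-equivariant, and
\[
D\kappa+\kappa D=1+\mathsf n,\qquad \mathsf n=[\bar\partial_1+d_X,\kappa].
\]
The operator $\mathsf n$ commutes with $D$. It is nilpotent, since each of its terms lowers the polynomial degree or raises the degree along $X$. Thus $\kappa(1+\mathsf n)^{-1}$ is a contracting homotopy for each column of both complexes.

\emph{Step 3: conclusion.} By Steps 1 and 2, the restriction of $\eta$ has a primitive $\beta$ in the total complex of $\mathcal K_{\mathrm{rd}}$. Since $\mathcal K$ is acyclic, the pair $(\eta,\beta)$ represents the unique relative class which lifts $\EK(\delta)$.

Apply $\ev_f$, and glue $\ev_f\beta$ with the partition of unity from Section \ref{sec2}. This gives a rapidly decreasing form $\beta'$ on $\Gamma\backslash X_\infty$ with $d\beta'=\ev_f\eta$. Let $\rho$ be a smooth function supported in $\Gamma\backslash X_\infty$ and equal to $1$ outside a compact set. Then $E_\Phi(f,\delta)$ is the integral of the compactly supported form $\ev_f\eta-d(\rho\beta')$. By rapid decay and Stokes' theorem, $\int_Yd(\rho\beta')=0$.
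\end{proof}

For any admissible $\Gamma$-invariant function $\varphi$, put
\[
\theta(\varphi,\delta,s)=\int_{t\in\RR_{>0}}t^{Ns}\sum_{x\in V}\varphi(x)\,\phi_\delta(x,th).
\]
This is a form on $Y$, entire in $s$. In the finite case its integral over $Y$ is entire by \eqref{decay}.

Let $E_\Phi(\varphi,\delta)\in\rH\otimes\CC$ be the class of $\theta(\varphi,\delta,0)$, which in the finite case means its integral. This is linear in $\varphi$ and agrees with the previous definition for elementary functions. The elementary summands of $\varphi$ are invariant under a subgroup of finite index, and pull-back to such a subgroup is injective on $\rH$. Therefore \emph{Proposition \ref{conjugation} holds for all admissible $\varphi$.}

\subsection{The archimedean integral}

Let $w$ be a critical weight. Fix $\iota\in J_T$ with $\Phi=\Phi_\iota$, and drop $\iota$ from the notation. Let $Q$ be the dual of $R^+$, and let $e\in\det_LV$ be dual to $dx$. Put
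\[
\delta_w=R^-\otimes Q\otimes(\sigma_1e\wedge\dots\wedge\sigma_de).
\]
This element transforms under $G$ by the same character as $w$. In particular it is $\Gamma$-invariant if $w$ is.

\begin{lemma}\label{arch}
Let $x\in V_\infty^\circ$. The form $\phi_{\delta_w}(x,h)\det(h)^s$ on $X^+$ is closed. For $\Re s\gg0$,
\[
\int_{F_x}\phi_{\delta_w}(x,h)\det(h)^s=c(s)\,w(x)\Nm P(x)^{-s}.
\]
The function $c(s)$ is meromorphic on $\CC$ and holomorphic at $0$. One has $c(0)=\pm\bp_\iota^{-1}$, with a sign depending only on $N$.
\end{lemma}

\begin{proof}
In this proof $P$ stands for $P_\Phi$. Use coordinates on $V_\Phi$ which are orthonormal for $h_0$, and scale the dual invariant so that $P^\ast(\ol z)=\ol{P(z)}$. For $\xi=h(\cdot,x)$ one then has
\[
P(x)P^\ast(\xi)=\det(h)\Nm P(x).
\]
So our form is locally the pull-back, under $h\mapsto\xi$, of a holomorphic form of top degree on $V_\Phi^\ast$. Hence it is closed. The integral converges for $\Re s\gg0$ by \eqref{growth}, and equivariance shows that it has the stated shape.

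To compute $c(s)$, let $\mathcal N=\{(x,\alpha):x\in M,\ \alpha\in\fn_x\}$. Consider the holomorphic form of top degree
\[
\beta=R^+(z)\,Q(\xi)\,e^{-\langle\xi,z\rangle}\big(P(z)P^\ast(\xi)\big)^s\,d\xi\wedge dz ,
\]
and the maps
\[
j_\theta:\mathcal N\to V_\Phi\times V_\Phi^\ast,\qquad j_\theta(x,\alpha)=\big(e^{\theta\alpha}x,\ \ol{e^{(2-\theta)\alpha}x}\big),\qquad0\le\theta\le1 .
\]
Integrating first over $\fn_x$, and omitting the factor $R^-$ from the formula of the lemma, we get
\[
\int_{\mathcal N}j_0^\ast\beta=c(s)\int_M\frac{dz}{P}=c(s)(2\pi i)^N\bp_\iota .
\]

Along the homotopy, $\langle\xi,z\rangle=|e^\alpha x|^2$ and $P(z)P^\ast(\xi)=|P(e^\alpha x)|^2$ are positive and independent of $\theta$. Write $\alpha=\alpha_0+r$, with $\alpha_0$ of trace zero and $r$ a real scalar. Then $|P(e^\alpha x)|=e^{Nr}$, and $|e^\alpha x|\gg e^{r+\epsilon|\alpha_0|}$ by \eqref{growth}. Therefore
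\[
e^{-|e^\alpha x|^2}|P(e^\alpha x)|^{2\Re s}\ll e^{-\epsilon'|\alpha|\Re s}.
\]
All other factors grow at most like $e^{C|\alpha|}$. For $\Re s\gg0$, Stokes' theorem now gives $\int j_0^\ast\beta=\int j_1^\ast\beta$.

By Mostow's decomposition \cite{Mo2}, the map $(x,\alpha)\mapsto e^\alpha x$ is a diffeomorphism $\mathcal N\to V_\Phi^\circ$. Our orientation of $\mathcal N$ corresponds to a real frame $(e_1,\dots,e_N,ie_1,\dots,ie_N)$. This differs from the complex orientation by a sign depending only on $N$. Hence
\[
c(s)(2\pi i)^N\bp_\iota=\pm\int_{V_\Phi}R^+(z)Q(\ol z)\,e^{-|z|^2}|P(z)|^{2s}\,d\ol z\wedge dz .
\]
The right-hand side converges near $s=0$ and is meromorphic on $\CC$ by \cite{At}. At $s=0$ it is the Gaussian integral $\pm(2\pi i)^NQ(\partial)R^+=\pm(2\pi i)^N$.
\end{proof}

\subsection{Special values}

The next proof uses the Thom form argument of Kudla--Millson \cite{KM}. See \cite{Br} for a related use of Mathai--Quillen forms.

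\begin{theorem}\label{values}
For every $\varphi$, the series $\zeta_\Gamma(\varphi,w,s)$ converges absolutely for $\Re s\gg0$. If $\varphi$ is admissible, it is meromorphic on $\CC$ and holomorphic at $0$, and
\[
\zeta_\Gamma(\varphi,w,0)_\iota=\pm\,\bp_\iota\cdot E_{\Phi_\iota}(\varphi_\iota,\delta_{w_\iota}),
\]
with a sign depending only on $N$.
\end{theorem}

\begin{proof}
Let $\Re s\gg0$. For $x\in V^\circ_\infty$ write
\[
\int_tt^{Ns}\phi_{\delta_w}(x,th)=w(x)\Nm P(x)^{-s}\,\eta_x .
\]
By Lemma \ref{arch}, the $\eta_x$ form an equivariant family of closed $(N-1)$-forms on $X$, with integral $c(s)$ over each normal slice to $X_x$. Let $r=\dist(h,X_x)$. By \eqref{growth} we have $|\eta_x|\ll e^{-kr}$, where $k$ is as large as we like when $\Re s$ is large.

For $x\in V^\circ$ in a fixed lattice, $\Nm P(x)\gg1$. Also $|w(x)|\ll|x|^C$, since the denominator of $w(x)$ is a non-zero algebraic number of polynomial height. The upper bound in \eqref{growth} therefore gives
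\begin{equation}\label{termwise}
\big|w(x)\Nm P(x)^{-s}\big|\,e^{-kr}\ll|x|^C\,|x|_h^{-k'},
\end{equation}
with $k'$ as large as we like.

In the finite case, Lemma \ref{long} shows that the sum of \eqref{termwise} over $x$ is bounded by a large negative power of $\hgt(h)$ on the region used in Proposition \ref{integral}. So it is integrable over $Y$, and we may unfold. This proves the absolute convergence. For admissible $\varphi$ only points of $V^\circ$ occur in $\theta$, and we obtain
\begin{equation}\label{unfold}
[\theta(\varphi,\delta_w,s)]=c(s)\,\zeta_\Gamma(\varphi,w,s).
\end{equation}

In the infinite case, let $\mathrm{Th}_x$ be an equivariant family of Thom forms for the $X_x$, supported within distance $1$. We claim that
\[
\eta_x-c(s)\mathrm{Th}_x=d\beta_x
\]
for an equivariant family $\beta_x$ with $|\beta_x|\ll e^{-kr}$. Integrating from infinity along normal geodesics reduces the claim to a closed form supported within bounded distance of $X_x$ and with fibre integral zero. The normal bundle of $X_x$ is homogeneous with compact isotropy groups, so the Thom isomorphism holds for invariant forms. This proves the claim.

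By \eqref{termwise}, the weighted sums of the $\mathrm{Th}_x$ and of the $\beta_x$ converge absolutely and locally uniformly. Integrating over compact cycles of $Y$ proves the absolute convergence of $\zeta_\Gamma$, and \eqref{unfold} for admissible $\varphi$.

In both cases the left-hand side of \eqref{unfold} is entire. The theorem now follows from Lemma \ref{arch}.
\end{proof}

\section{Test functions}\label{sec5}

We show that admissibility can be arranged at the cost of factors in $T$. The reason is that a critical character takes irrational values on the stabilizers of singular points.

In this section $v$ is a place with $L_v=\QQ_p$. Call a cocharacter $\lambda$ of $G$ over $L_v$ \emph{positive} if every relatively invariant polynomial on $V\otimes_L\ol{L}_v$ has weight $\geq0$ under $\lambda$, and $P$ has weight $>0$.

\begin{lemma}\label{irrational}
If $\chi$ is critical and $\lambda$ is positive, then $\chi(\lambda(p))\notin\QQ$.
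\end{lemma}

\begin{proof}
Fix $\iota\in J_T$, and let $(\nu_\sigma)_{\sigma\in J_L}$ be the algebraic character of $w_\iota$. Choose an isomorphism $j:\CC\cong\ol\QQ_p$. The algebraic character then defines a continuous homomorphism $\nu_j:G(L\otimes\QQ_p)\to\ol\QQ_p^\times$.

The homomorphism
\[
G(L_f)\to\QQ,\qquad g\mapsto\ord_p\big(j\chi_\iota(g)/\nu_j(g_p)\big)
\]
is trivial on $G(L)$ and on compact open subgroups. By the finiteness of the class number its image is finite, hence zero.

There is exactly one $\sigma$ such that $j\sigma$ induces $v$, and so
\[
\ord_pj\chi_\iota(\lambda(p))=\langle\nu_\sigma,\lambda\rangle .
\]
This is negative if $\sigma\in\Phi_\iota$ and non-negative otherwise. Both cases occur as $j$ varies, whereas the valuation of a rational number does not depend on $j$.
\end{proof}

\begin{lemma}\label{slice}
Let $(G,V)$ be of parabolic type. Every $x\in V(L_v)$ with $P(x)=0$ is fixed by a positive cocharacter. So is every $\xi\in V^\ast(L_v)$ with $P^\ast(\xi)=0$.
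\end{lemma}

\begin{proof}
For $x=0$ take the scalars. Otherwise the graded Jacobson--Morozov theorem gives an $\mathfrak{sl}_2$-triple $(x,H,x')$ over $L_v$ with $H\in\fm_0$ and $x'\in\fm_{-1}$. The cocharacter $\lambda(t)=t^2\cdot t^{-H}$ fixes $x$.

We have $V=[\fm_0,x]\oplus V'$, where $V'$ is the centralizer of $x'$ in $V$, and $\lambda$ has positive weights on $V'$. The slice $x+V'$ is transversal to the orbit of $x$, so it meets $V^\circ$. A relative invariant therefore restricts to a non-zero quasi-homogeneous polynomial on the slice. Its weight is $\geq0$, and it is $>0$ if the invariant vanishes at $x$.

For $\xi$, apply the same argument to $V^\ast=\fm_{-1}$ and invert the cocharacter.
\end{proof}

\begin{proposition}\label{reduce}
In the finite case, let $(G,V)$ be of parabolic type and let $\chi$ be critical. Choose places $v\ne v'$ with completions $\QQ_p$ and $\QQ_{p'}$. For every $T$-valued Schwartz function $\varphi$ there is a finite expansion
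\[
Z(\varphi,\chi,s)=\sum_ir_i(p^{-s})\,r_i'(p'^{-s})\,Z(\varphi_i,\chi,s).
\]
Here the $\varphi_i$ are $T$-valued and admissible, and $r_i,r_i'\in T(q)$ are regular at $q=1$.
\end{proposition}

\begin{proof}
Let $\mathcal R$ be the local ring of $T[q]$ at $q=1$. For $g\in G(L_v)$ put $\tilde\chi(g)=\chi(g)q^{\ord_p\det g}$. For a $G(L_v)$-module $\cS$ of functions, let $\cS_\chi$ be the quotient of $\cS\otimes_T\mathcal R$ by the relations $\varphi=\tilde\chi(g)\varphi_g$. The zeta function respects these relations when $q=p^{-s}$.

Consider the orbit of a point $x$ with $P(x)=0$. The module $\cS(G(L_v)x)_\chi$ is killed by $\tilde\chi(g)-\mathsf m(g)$ for every $g\in G_x(L_v)$. Here $\mathsf m$ is the modulus character of the stabilizer or its inverse, so $\mathsf m(g)\in\QQ$. By Lemmas \ref{irrational} and \ref{slice}, one of these elements is a unit of $\mathcal R$. So the module is zero.

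There are finitely many orbits over $\ol L_v$ by \cite{Vi}, and hence finitely many over $L_v$. By right exactness, the functions supported in $V^\circ(L_v)$ generate $\cS(V(L_v))_\chi$.

At $v'$, let $\cS'$ be the space of $T$-valued functions whose Fourier transform is supported in $\{P^\ast\neq0\}$. This condition is stable under $\Aut(\CC)$. Therefore $(\cS(V(L_{v'}))/\cS')\otimes_T\CC$ is the space of Schwartz functions on $\{P^\ast=0\}$, twisted by a character with rational values. The same argument shows that $\cS'$ generates $\cS(V(L_{v'}))_\chi$.

Write $\varphi$ as a sum of pure tensors and apply both statements.
\end{proof}

\section{Deligne's conjecture for prehomogeneous zeta functions}\label{sec6}

We now combine the conjugation law with the formula for the special values.

\begin{theorem}\label{main}
Let $(G,V,P)$ be a unimodular space over a totally imaginary field $L$, and let $\varphi:V_f\to T$ be a Schwartz function.
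\begin{enumerate}
\item In the finite case, let $\chi:G(L_f)\to T^\times$ be critical, with restriction $\omega$ to the scalars. Assume that $(G,V)$ is of parabolic type or that $\varphi$ is admissible. Put $Z(s)=Z(\varphi,\chi,s)$.
\item In the infinite case, let $w$, $\omega$ and $\Gamma$ be as in Section \ref{sec1}. Assume that $P(x_v)\ne0$ on the support of $\varphi$, for some finite place $v$. Put $Z(s)=Z_\Gamma(\varphi,w,\omega,s)$.
\end{enumerate}
In both cases $Z(s)$ is meromorphic on $\CC$ and holomorphic at $s=0$, and
\[
Z(0)\in(\rH\otimes T)\cdot c^+(\omega)\,\bp\,\Delta^{n-1}.
\]
\end{theorem}

\begin{proof}
We first reduce to admissible functions. In case (1), Proposition \ref{reduce} and \eqref{adelic} express $Z(s)$ as a finite linear combination of functions $Z_\Gamma(\varphi',w,\omega,s)$ with $\varphi'$ admissible. The coefficients are meromorphic, and at $s=0$ they are holomorphic with values in $T$.

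In case (2), choose $v'\neq v$ with $L_{v'}=\QQ_p$, and let $\pi\in L_f^\times$ be $p$ at $v'$ and $1$ elsewhere. The function $\varphi'=\varphi-p^{-n}\varphi_\pi$ has integral zero over $V(L_{v'})$, so it is admissible. We have
\[
Z_\Gamma(\varphi',w,\omega,s)=\big(1-\omega(\pi)^{-1}p^{ns-n}\big)Z(s).
\]
By Lemma \ref{irrational} for $G=\Gm$, the factor lies in $T^\times$ at $s=0$. In both cases the analytic assertions now follow from Theorem \ref{values}.

Let $\tau\in\Aut(\CC)$ and $\iota\in J_T$. Let $a$ and $b$ be the elements attached to $(\Phi_\iota,\tau)$ in Proposition \ref{conjugation}. Conjugation permutes the $d$ factors $\sigma e$ of $\delta_{w_\iota}$, each of degree $n$. Hence
\[
b\cdot\delta_{w_\iota}^\tau=\varepsilon_{\Phi_\iota}(\tau)^n\,b^{-\mu_{\tau\iota}}\,\delta_{w_{\tau\iota}},\qquad\text{where } b^\mu=\prod_\sigma b_\sigma^{\mu(\sigma)} .
\]
For admissible $\varphi'$, Proposition \ref{conjugation} and Theorem \ref{values} give
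\[
\tau\big(\zeta_\Gamma(\varphi',w,0)_\iota/\bp_\iota\big)=\varepsilon_{\Phi_\iota}(\tau)^n\,b^{-\mu_{\tau\iota}}\,\zeta_\Gamma(\varphi'_{a^{-1}},w,0)_{\tau\iota}/\bp_{\tau\iota}.
\]
Averaging against $\omega$ turns the translation by $a^{-1}$ into the factor $\omega_{\tau\iota}(a)$. By \eqref{Delta}, division by $\Delta^n$ removes the sign. So $F=Z(0)\,\bp^{-1}\Delta^{-n}$ satisfies
\begin{equation}\label{reciprocity}
\tau(F_\iota)=k_\omega(\tau,\iota)\,F_{\tau\iota},\qquad k_\omega(\tau,\iota)=\omega_{\tau\iota}(a)\,b^{-\mu_{\tau\iota}}.
\end{equation}

The factor $k_\omega$ does not depend on $(G,V)$, and $k_{\omega^j}=k_\omega^j$. Apply \eqref{reciprocity} to $G=\Gm$ with the characters $\omega^2$ and $\omega^3$, using Tate's test functions. It follows that
\[
F'=L(\omega^3,0)/L(\omega^2,0)
\]
also satisfies \eqref{reciprocity} with the factor $k_\omega$. By Lemma \ref{quotient}, $F'$ is invertible and lies in $T^\times c^+(\omega)\Delta$.

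Thus $\tau((F/F')_\iota)=(F/F')_{\tau\iota}$ for all $\tau$ and $\iota$, which means that $F/F'\in\rH\otimes T$. Since $\Delta^2\in T^\times$, the theorem follows.
\end{proof}

For split groups the period is again the Deligne period of a Hecke character, up to the factor $\Delta$.

\begin{corollary}\label{split}
In the situation of Theorem \ref{main}(1), suppose that $(G,V,P)$ is defined over $\QQ$ and that $G$ is split with $\ell$ positive roots. Then
\[
Z(\varphi,\chi,0)\in T\cdot\Delta^{n-1}\,c^+\big(\omega|\cdot|^{-\ell}\big).
\]
For cubic, quartic and quintic rings one has $(n,\ell)=(4,1)$, $(12,4)$ and $(40,16)$.
\end{corollary}

\begin{proof}
Take $dx$ rational over $\QQ$. The orbit map of a rational point pulls $dx/P$ back to a rational invariant volume form on $G$. The integral of such a form over a maximal compact subgroup of $G(\CC)$ lies in $(2\pi i)^{n-\ell}\QQ^\times$, cf.\ \cite{Ma}. Hence $p_\sigma\in(2\pi i)^{-\ell}\QQ^\times$, and $p_{\ol\sigma}=\ol{p_\sigma}$.

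Up to a rational constant at each place, these are the factors by which the numbers $\pi_{\iota,\sigma}$ in \eqref{cplus} change under the Tate twist by $-\ell$. The twisted character is still critical with respect to $\Phi_\iota$, because $\mu_\iota\le-n<-\ell$ on $\Phi_\iota$. Therefore $c^+(\omega)\bp=c^+(\omega|\cdot|^{-\ell})$ modulo $T^\times$.
\end{proof}

Finally we deduce \eqref{hurwitz}. Let $L=T=\QQ(i)$, and let $\GL_2$ act on binary cubic forms by $g\cdot x(u_1,u_2)=\det(g)^{-1}x((u_1,u_2)g)$. Then $P=\disc$. Take $w_\iota=\iota(P)^{-k}$ and let $\varphi$ be the characteristic function of the integral forms. Let $\chi=\chi_0\circ\det$, where $\det$ is now the determinant of $\GL_2$ and $\chi_0$ is the unramified Hecke character with $\chi_0(a)=a^{-2k}$ on $L^\times$.

By the Delone--Faddeev correspondence, $Z(\varphi,\chi,0)$ is the sum in \eqref{hurwitz}. It converges absolutely for $k>2$ by \cite{Wr}. We may take $\Delta=1$, and $\bp_\iota\in(2\pi i)^{-1}\QQ^\times$. By Hurwitz's theorem $L(\chi_0^2,0)\in\QQ^\times\varpi^{4k}$, so $c^+(\chi_0^2)=\varpi^{4k}$ modulo $T^\times$ by Theorem \ref{kufner}. The sum therefore lies in $\QQ(i)\,\varpi^{4k}/\pi$. It is real, because complex conjugation permutes the cubic $\ZZ[i]$-algebras.

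\end{document}
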